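\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{proposition}[teo]{Proposition}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\GSp}{{\rm GSp}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\rb}{\bar{\rho}}
\newenvironment{proof}{\noindent Proof:\ }{\hfill$\Box$\medskip}

\begin{document}
\title{{\bf The level $1$ case of Serre's conjecture for symplectic representations of small weight}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $w\le 5$ be odd and $p>2w+3$. We prove that there is no irreducible symplectic mod $p$ representation of $G_\Q$ with level $1$, multiplier $\chi^w$ and distinct Fontaine--Laffaille weights in $[0,w]$. In dimension $4$ we prove the same for $w\le 9$. The proof moves to the prime $2$. There we show, in any dimension, that a crystalline representation of conductor $1$ with Hodge--Tate weights in $[0,5]$ is a successive extension of powers of the cyclotomic character. This also extends from degree $3$ to degree $5$ the theorem of Fontaine and Abrashkin on smooth proper schemes over $\Z$.
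\end{abstract}

\section{Introduction}

Dieulefait [Di], and independently Khare and Wintenberger [K-W1], proved that $G_\Q$ has no irreducible two-dimensional mod $p$ representation of level $1$ and Serre's weight $2$. The purpose of this article is to extend this theorem to higher dimensions and weights.

Let $\chi$ be the cyclotomic character, $p$-adic or mod $p$, with Hodge--Tate weight $1$. Let $w$ be odd and $p>w+1$. We say that a continuous representation
$$\rb:G_\Q\rightarrow \GSp_n(\bar\F_p)$$
has {\it level $1$ and motivic weight $w$} if it is unramified outside $p$, its multiplier is $\chi^w$, and it is Fontaine--Laffaille at $p$ with $n$ distinct weights in $[0,w]$. Such a representation is odd, and $n\le w+1$. The case treated in [Di] is $w=1$. In dimension $n$, the analogue of Serre's weight $2$ is the set of weights $\{0,1,\dots,n-1\}$.

Our main result (theorem \ref{main}) says that for $p>2w+3$ such a representation is never irreducible if $w\le 5$, nor if $n\le 4$ and $w\le 9$. In particular this settles the analogue of weight $2$ for $\GSp_4$ and $\GSp_6$. In characteristic $2$ we prove a version for weights in $[0,5]$ that needs neither self-duality nor distinct weights, and holds in every dimension (theorem \ref{mod2}).

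These are cases of the generalized Serre's conjecture (cf. [H-T], [GHS]). It predicts that an irreducible $\rb$ as above comes from a level $1$ cuspidal automorphic representation of motivic weight at most $w$, and in dimension $n>1$ there is none for $w<11$ (cf. [C-L]). In dimension $2$ the conjecture is now a theorem, by [Kh] in level $1$ and by [K-W2] and [Ki] in general. The method has also been carried over to some real quadratic fields (see for example [D-P]). In higher dimension the lifting theorems of [BLGGT] allow one to change the prime, but one needs a small prime at which to conclude. The unconditional results of this kind known to us, due to Fontaine [Fo] and Abrashkin [Ab], stop at Hodge--Tate weights in $[0,3]$. They would suffice for $w=3$. The cases $n\ge4$, $w\ge5$ need new $2$-adic results, which take up most of this article.

The proof has three steps. The first follows the strategy of [Di] and [K-W1]: we lift $\rb$ without adding ramification, place the lift in a compatible system, and take a $2$-adic member $V$. The second shows that the image of $V$ is a pro-$2$ group. It compares discriminant bounds with a bound for the ramification at $2$, as in [Tat] and [Fo]. Ramification bounds beyond the Fontaine--Laffaille range were obtained by Caruso and Liu [Ca-L] and, with Wach modules, by \v{C}oupek [Cou]. Our application leaves little room in the constant, so we prove the bound that we need.

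The third step contains the main new idea. The Wach module attaches an integer to each inclusion of index $2$ between stable lattices of $V$. If the weights lie in an interval of length $10$, we show that some descending chain of lattices has non-increasing integers. It follows that the mean Hodge--Tate weight of each constituent of $V$ is an integer, whereas purity forces it to be $w/2$. The length $10$ is optimal, because of Ramanujan's $\Delta$. This step was suggested by the Harder--Narasimhan theory of Fargues [Fa] and of Levin and Wang-Erickson [L-W].

The statement one would like is non-existence for all $w\le9$ in every dimension. We do not reach it for $n\ge6$ and $w=7,9$. In those cases only the second step is missing; see section 6.

\section{Minimal lifts, potential automorphy and switching to the prime $2$}

Let $\rb$ be irreducible of level $1$ and motivic weight $w$, with $p>2w+3$. Then $p\ge 2(n+1)$. We work over the ring of integers $\mathcal O$ of a large enough finite extension of $\Q_p$. The construction below is the method of Khare and Wintenberger; for symplectic groups see also [B-G] and [BCG].

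We first check that $\rb$ remains irreducible on $G_{\Q(\zeta_p)}$. Otherwise $\rb\cong\rb\otimes\chi^j$ with $\chi^j\ne1$. Identify the characters of tame inertia at $p$ with elements of $\mathbb R/\Z$, by sending the $k$-th power of the fundamental character of level $f$ to $k/(p^f-1)$. By Fontaine--Laffaille theory, the characters occurring in $\rb$ lie in $[0,w/(p-1)]$. This arc has length less than $1/2$, so it contains no coset of a non-trivial finite subgroup. This is a contradiction.

Let $R$ be the universal ring for $\GSp_n$-valued deformations of $\rb$ that have multiplier $\chi^w$, are unramified outside $p$, and are Fontaine--Laffaille at $p$. The weights are distinct and lie in an interval of length at most $(p-2)/2$. In this situation Booher ([Bo], section 5) shows that the condition at $p$ is formally smooth, with tangent space of dimension $h^0(\Q_p,\mathfrak{sp}_n)+n^2/4$. Complex conjugation has multiplier $-1$, so $h^0(\mathbb R,\mathfrak{sp}_n)=n^2/4$. By the previous paragraph, $\mathfrak{sp}_n$ and $\mathfrak{sp}_n(1)$ have no $G_\Q$-invariants. The Greenberg--Wiles formula then shows that the Selmer group and the dual Selmer group have the same dimension $g$. Hence
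$$R\cong \mathcal O[[X_1,\dots,X_g]]/(f_1,\dots,f_g),\qquad \dim R\ge1.$$

Next we show that $R$ is finite over $\mathcal O$. Let $F_0$ be the compositum of two imaginary quadratic fields of coprime discriminants in which $p$ splits. It is unramified over its real subfield at all finite places. It is also linearly disjoint from the field cut out by $\rb$ and $\zeta_p$, which ramifies only at $p$. On restriction to a CM field, a symplectic representation with multiplier $\chi^w$ becomes totally odd and polarized in the sense of [BLGGT]. Fontaine--Laffaille lifts are potentially diagonalizable ([BLGGT], Lemma 1.4.3). Since $p\ge2(n+1)$ and $\rb|_{G_{F_0(\zeta_p)}}$ is irreducible, the following three results of [BLGGT] apply.
\begin{itemize}
\item[(a)] (Theorem 4.3.1) $\rb|_{G_{F_0}}$ has a polarized lift $r_0$ with multiplier $\chi^w$, unramified outside $p$ and Fontaine--Laffaille above $p$.
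\item[(b)] (Theorem 4.5.1) $r_0$ becomes automorphic, of level prime to $p$, over a CM extension $F/F_0$ linearly disjoint from the field cut out by $\rb$ and $\zeta_p$.
\item[(c)] (Theorem 2.3.2, due to Thorne) Above $p$, fix irreducible components of the crystalline lifting rings containing the local restrictions of $r_0|_{G_F}$. Let $R'$ be the universal ring for polarized deformations of $\rb|_{G_F}$ with multiplier $\chi^w$, unramified outside $p$ and lying on these components. Then $R'$ is finite over $\mathcal O$.
\end{itemize}
The Fontaine--Laffaille lifting ring of $\rb|_{G_{\Q_p}}$ is a power series ring. So we can choose the components in (c) to contain the restrictions of all Fontaine--Laffaille lifts, and restriction gives a map $R'\to R$. Modulo the maximal ideal of $R'$, the universal deformation over $R$ has finite image. The ring $R$ is topologically generated by traces, because $\rb$ is irreducible and $\mathfrak{sp}_n$ is a direct summand of $\mathfrak{gl}_n$. Thus every quotient of $R/\mathfrak m_{R'}R$ by a prime ideal is generated by finitely many sums of roots of unity, and is finite. Therefore $R$ is finite over $R'$, and hence over $\mathcal O$.

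Since $\dim R\ge1$, the ring $R$ has a $\bar\Q_p$-point. It gives a symplectic lift $\rho$ of $\rb$, unramified outside $p$ and crystalline with the same weights. By [BLGGT], Theorem 4.5.1, Corollary 4.5.2 and Theorem 5.5.1, $\rho$ becomes automorphic over a totally real Galois field $M$, over which it remains irreducible, and it belongs to a strictly pure compatible system. Let $V$ be a (semisimple) $2$-adic member of this system.

Let $q$ be any prime and let $M'\subseteq M$ be a decomposition field at $q$. Then $M/M'$ is solvable, and $M'$ has a place $v$ with $M'_v=\Q_q$. By solvable descent ([BLGGT], Lemma 2.2.2), $\rho|_{G_{M'}}$ is attached to a cuspidal representation $\Pi$, and by Chebotarev so is $V|_{G_{M'}}$. Local-global compatibility holds at all finite places ([Ca1], [Ca2]). Applied to $\rho$, it shows that $\Pi_v$ is unramified. Applied to $V$, it shows that $V$ is unramified at $q$ if $q\ne2$, and crystalline if $q=2$.

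Regard $V$ as a representation over $\Q_2$, and let $V_0$ be an irreducible constituent. A crystalline character of $G_\Q$ unramified outside $2$ is a power of $\chi$. So $\det V_0=\chi^h$, where $h$ is the sum of the Hodge--Tate weights of $V_0$. By purity, $h=(w/2)\dim V_0$. We have proved:

\begin{lema}\label{switch}
Let $\rb$ be irreducible of dimension $n$, level $1$ and motivic weight $w$, with $p>2w+3$. Then there is an $n$-dimensional representation $V\cong V^\vee\otimes\chi^w$ of $G_\Q$ over a finite extension of $\Q_2$, unramified outside $2$ and crystalline with Hodge--Tate weights in $[0,w]$. Every irreducible $\Q_2$-constituent of $V$ has mean Hodge--Tate weight $w/2$.
\end{lema}

Theorem \ref{mod2} below shows that the image of $V$ is a pro-$2$ group if $w\le5$ or $n\le4$. Theorem \ref{slope} shows that for such an image, and $w\le10$, the mean weight of each constituent is an integer. Since $w$ is odd, we conclude:

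\begin{teo}\label{main}
Let $w$ be odd and let $p>2w+3$ be a prime. Suppose that $w\le5$, or that $n\le4$ and $w\le9$. Then there is no irreducible representation $G_\Q\to\GSp_n(\bar\F_p)$ of level $1$ and motivic weight $w$.
\end{teo}

\section{Wach modules and ramification at $2$}

In this section and the next, $w$ is any positive integer. Put $G=G_{\Q_2}$, $K_m=\Q_2(\zeta_{2^m})$, $K_\infty=\bigcup K_m$ and $\Gamma=\Gal(K_\infty/\Q_2)=\Z_2^*$. Let $\sigma$ and $\gamma$ be the elements $-1$ and $5$ of $\Gamma$. On $\Z_2[[X]]$ we have the operators
$$\varphi(X)=(1+X)^2-1,\qquad g(X)=(1+X)^{\chi(g)}-1\quad(g\in\Gamma).$$
Put $A=\F_2[[X]]$ and $E=\F_2((X))$, with the valuation $v(X)=1$. The field $E$ is the field of norms of $K_\infty/\Q_2$. In it,
\begin{equation}\label{action}
\sigma(X^{-1})=X^{-1}+1,\qquad \gamma(X)=X+X^4+X^5.
\end{equation}
Let $D$ be Fontaine's exact functor to $(\varphi,\Gamma)$-modules. For $W$ killed by $2$ it is given by $D(W)=(E^{\rm sep}\otimes W)^{G_{K_\infty}}$.

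Let $V$ be a crystalline $\Q_2$-representation of $G$ whose weights lie in an interval of length $w$. Our conclusions are unchanged by Tate twists, so we assume that the weights are $-h_1,\dots,-h_d$ with $0\le h_i\le w$. Each stable lattice $T\subset V$ has a Wach module $N(T)\subset D(T)$, by results of Wach, Colmez and Berger (see [Be], sections II.1, III.3 and III.4, and also [K-R]). It is a free $\Z_2[[X]]$-module of rank $d$ which spans $D(T)$ and is stable under $\varphi$ and $\Gamma$. It has the following properties.
\begin{itemize}
\item[(W1)] $\Gamma$ acts trivially on $N(T)/XN(T)$.
\item[(W2)] If $P$ is the matrix of $\varphi$, then $(X+2)^wP^{-1}$ is integral, and $\det P$ is a unit times $(X+2)^{h_1+\dots+h_d}$.
\item[(W3)] $N$ is an additive functor, and $N(T')=N(T)\cap D(T')$ for stable lattices $T'\subset T$.
\end{itemize}
Modulo $2$, property (W1) can be improved. We use this improvement in both of the remaining steps.

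\begin{lema}\label{gamma}
Let $\bar N=N(T)/2N(T)$. Then $(\gamma-1)X^i\bar N\subseteq X^{i+2}\bar N$ for all $i\ge0$. For $m\ge2$, the subgroup $1+2^m\Z_2$ of $\Gamma$ acts trivially on $\bar N/X^{2^{m-1}}\bar N$.
\end{lema}

\begin{proof}
By (W1), the matrix of $g\in\Gamma$ on $N(T)$ is $1+XC_g$ modulo $X^2$, with $C_g\in M_d(\Z_2)$. We have $C_{gg'}=C_g+\chi(g)C_{g'}$. The relation $\sigma\gamma=\gamma\sigma$ gives $C_\sigma-C_\gamma=C_\gamma+5C_\sigma$, that is, $C_\gamma=-2C_\sigma$. So the matrix of $\gamma$ on $\bar N$ is $1$ modulo $X^2$. By (\ref{action}) we also have $(\gamma-1)X^iA\subseteq X^{i+3}A$, and the first claim follows. For the second, $1+2^m\Z_2$ is topologically generated by $\gamma^{2^{m-2}}$, and $\gamma^{2^{m-2}}-1=(\gamma-1)^{2^{m-2}}$ on $\bar N$.
\end{proof}

We use the upper numbering of [Se]. For $t>0$ we have $\Gamma^t=1+2^{\lceil t\rceil}\Z_2$, so the inverse Herbrand function of $K_\infty/\Q_2$ is
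$$\psi(t)=\int_0^t2^{\lceil x\rceil-1}dx.$$
In particular $\psi(m)=2^m-1$ for integers $m\ge 0$, and $\psi(13/4)=9$.

\begin{proposition}\label{ram}
If $\psi(t)>2w-1$, then $G^t$ acts trivially on $W=T/2T$.
\end{proposition}

\begin{proof}
Let $g\in G^t$, $s=\psi(t)$ and $m=\lceil t\rceil$. Then $2^m\ge s+1>2w$. By lemma \ref{gamma}, $g$ acts trivially on $\bar N/X^{w+1}\bar N$. It also acts trivially on $A/X^{w+1}A$.

Let $L/\Q_2$ be the field cut out by $W$, and let $E'=k((\pi))$ be the field of norms of $LK_\infty$. It is a finite Galois extension of $E$, of ramification index $e$ say, on which $G$ acts. We have $\bar N\subset E'\otimes W$. Put
$$r=(\psi_{E'/E}(s)+1)/e.$$
By [Wi], Proposition 3.3.2, the lower ramification number of an element of $\Gal(LK_\infty/\Q_2)$ acting on $E'$ is the limit of its lower ramification numbers on the fields $LK_j$. For large $j$ we therefore have $\psi_{LK_j/K_j}=\psi_{E'/E}$, and so $\psi_{LK_j/\Q_2}(t)=\psi_{E'/E}(s)$. Applying the same result to $g$ gives
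\begin{equation}\label{move}
v(g\pi-\pi)\ge r.
\end{equation}

Fix a basis $n_1,\dots,n_d$ of $\bar N$, and let $P$ be the matrix of $\varphi$ in it. For a linear form $\lambda:W\to\F_2$, extended $E'$-linearly, put $f_\lambda=(\lambda(n_1),\dots,\lambda(n_d))$. The map $\lambda\mapsto f_\lambda$ is additive and injective. The vector $f=f_\lambda$ satisfies $f^{(2)}=fP$, where $f^{(2)}$ is obtained by squaring each coordinate. Let $v(f)$ be the least valuation of a coordinate. Since $P$ and $X^wP^{-1}$ are integral, we get $0\le v(f)\le w$ whenever $f\ne0$.

So it suffices to prove that $v(f_{g\lambda}-f_\lambda)>w$. We have $(g\lambda)(n_i)=g(\lambda(g^{-1}n_i))$, hence $v(f_{g\lambda}-g(f))>w$. It remains to prove that $v(g(f)-f)>w$.

Write $f=B(\pi)$, where $B$ is a vector of polynomials over $k[[X]]$. Let $Q$ be the minimal polynomial of $\pi$ over $k((X))$. It divides $B^{(2)}-BP$. Extend $v$ to the Gauss valuation on $E'[Y]$ with $v(Y)=r$. Letting $\tau$ run through the inertia group of $E'/E$, we find by [Se], IV, \S3, Lemma 3, that
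$$v(Q(\pi+Y))=\sum_\tau\min\big(r,v(\tau\pi-\pi)\big)=s+1>2w.$$
Therefore the vector $C(Y)=B(\pi+Y)-f=\sum_{i\ge1}c_iY^i$ satisfies
$$v(C^{(2)}-CP)>2w.$$
We claim that $v(c_iY^i)>w$ for all $i$. The term of degree $i$ in $C^{(2)}$ is zero for odd $i$. For even $i$ it is $(c_{i/2}Y^{i/2})^{(2)}$, which has valuation greater than $2w$ by induction. In both cases $v(c_iPY^i)>2w$, and multiplying by $P^{-1}$ proves the claim.

Substituting $Y=g\pi-\pi$ and using (\ref{move}), we obtain $v(B(g\pi)-f)>w$. Finally $g$ fixes $k$, and it fixes $X$ modulo $X^{w+1}$, so $v(g(f)-B(g\pi))>w$.
\end{proof}

For a finite extension $L$ of $\Q_2$, or a finite Galois extension $L$ of $\Q$, let $\delta(L)$ be the $2$-adic valuation of the different, normalized so that $2$ has valuation $1$.

\begin{lema}\label{disc}
Let $L/\Q$ be a totally imaginary Galois extension of degree $m$, unramified outside $2$. Suppose that $\delta(L)\le\frac{17}{4}(1-\frac1m)$ or that $\delta(L)\le\frac{33}{8}$. Then $\Gal(L/\Q)$ is a $2$-group.
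\end{lema}

\begin{proof}
Harbater ([Ha], Theorem 2.25) proved that a Galois extension of $\Q$ unramified outside $2$ and of degree less than $272$ is a $2$-extension. So suppose that $m\ge272$. Then the second hypothesis implies the first. The unconditional bound of Odlyzko and Poitou [Po] for totally imaginary fields gives
$$\delta(L)\log2=\tfrac1m\log|{\rm disc}\,L|\ \ge\ 3.1082-6.861\,m^{-2/3}.$$
Since $2.9458<\frac{17}{4}\log 2<2.9459$, it follows that
$$0.1623+2.9458/m\le6.861\,m^{-2/3}.$$
For $m\ge272$ the right side is less than $0.1635$, which forces $m>2400$. But then the right side is less than $0.04$, a contradiction.
\end{proof}

\begin{teo}\label{mod2}
Let $W$ be a representation of $G_\Q$ over a finite field of characteristic $2$, unramified outside $2$. Its image is a $2$-group in each of the following cases:
\begin{itemize}
\item[(i)] $W|_G$ is a quotient of a lattice in a crystalline representation with Hodge--Tate weights in $[0,5]$;
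\item[(ii)] $W$ is semisimple and self-dual, of dimension at most $4$.
\end{itemize}
In particular, in these cases $W$ is trivial if it is irreducible.
\end{teo}

\begin{proof}
(i) Let $L$ be the field cut out by $W$ and $\sqrt{-1}$, and let $m$ be its degree. By proposition \ref{ram}, the image $\bar G^t$ of $G^t$ in $\Gal(L/\Q)$ is trivial for $t>13/4$. Thus
$$\delta(L)=\int_{-1}^\infty\Big(1-\frac1{|\bar G^t|}\Big)dt\le\frac{17}4\Big(1-\frac1m\Big),$$
and lemma \ref{disc} applies.

(ii) We adapt the method of Tate [Tat], with the refinement of Moon and Taguchi [M-T]. Enlarge the field of coefficients $\F$ so that the constituents of $W$ are absolutely irreducible. If a constituent $W_0$ has dimension at most $2$, then $W_0\oplus W_0^\vee$ is symplectic. A constituent of larger dimension is self-dual, and a non-trivial self-dual irreducible representation in characteristic $2$ is symplectic (Fong's lemma). So it is enough to treat a representation $W$ with values in $\Sp_4(\F)$. Define $L$ as in (i). We show that $\delta(L)\le33/8$.

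Let $M'/M$ be an abelian extension of exponent $2$ of $2$-adic fields, and let $e$ be the absolute ramification index of $M$. Its characters have conductor exponent at most $2e+1$. At least half of them come from square roots of units, and these have conductor exponent at most $2e$. By the conductor-discriminant formula,
\begin{equation}\label{step}
\delta(M')\le\delta(M)+2+\frac1{2e}.
\end{equation}

Let $I\subset\Sp_4(\F)$ be the image of wild inertia at $2$. If $I$ has exponent at most $2$, we apply (\ref{step}) with $M$ tamely ramified and get $\delta(L)<3$. Assume from now on that the exponent is larger.

The subspace $U=W^I\cap(W^I)^\perp$ is non-zero, isotropic and $G$-stable. If $I$ acted trivially on $U^\perp/U$, it would lie in the unipotent radical of a maximal parabolic subgroup of $\Sp_4$. In characteristic $2$ both such radicals have exponent $2$. So $U$ is a line and $I$ acts non-trivially on $U^\perp/U$. The line that it fixes there gives a $G$-stable Lagrangian plane $U'\supset U$. Let $M/\Q_2$ be the field cut out by $U'$. The completion of $L$ has exponent at most $2$ over $M$.

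We claim that $\delta(M)\le2$. The characters $U$ and $U'/U$ of $G$ have odd order, so they are unramified. If they are equal, then $M\subset\Q_2^{\rm nr}(\zeta_8)$ and the claim holds. Otherwise let $M_0$ be the unramified field that they cut out. The class of $U'$ in $H^1(M_0,\F)=M_0^*\otimes\F$ is an eigenvector of Frobenius with eigenvalue different from $1$. So the valuation map $M_0^*\otimes\F\to\F$ kills it. Thus $M/M_0$ is generated by square roots of units, its characters have conductor exponent at most $2$, and the claim follows.

The ramification index $e$ of $M$ is a power of $2$. If $e\ge4$, then (\ref{step}) gives $\delta(L)\le33/8$. If $e\le2$, then $\delta(M)\le3/2$ and $\delta(L)\le4$. We conclude by lemma \ref{disc}.
\end{proof}

\section{Chains of lattices in $2$-adic representations of conductor $1$}

Let $V$ be a $\Q_2$-representation of $G_\Q$, unramified outside $2$ and crystalline with weights $-h_1,\dots,-h_d$, where $0\le h_i\le w$. In this section ``lattice'' means $G_\Q$-stable lattice.

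Let $T'\subset T$ be lattices with $2T\subseteq T'$. By (W3), the module $M=N(T)/N(T')$ is an $A$-lattice in the $E$-vector space $D(T/T')$. It is a quotient of $N(T)/2N(T)$, so by (W1), (W2) and lemma \ref{gamma},
\begin{equation}\label{inherit}
X^wM\subseteq A\varphi(M)\subseteq M,\qquad(\sigma-1)M\subseteq XM,\qquad(\gamma-1)M\subseteq X^2M.
\end{equation}
If $T'$ has index $2$, then $D(T/T')=E$ and $M=X^aA$ for an integer $a\in[0,w]$. We call $a$ the {\it label} of $T/T'$. It does not change when $T$ and $T'$ are both multiplied by $2$. In general, the labels along a composition series of $T/T'$ add up to the valuation of the determinant of $\varphi$ on $M$.

Now let $T_0\supset T_1\supset T_2$ be lattices, each of index $2$ in the previous one. If $T_0/T_2$ is killed by $2$, it has a basis $e_1,e_2$ with $e_1\in T_1/T_2$ and
$$g(e_2)=e_2+\eta(g)e_1,\qquad \eta:G_\Q\to\F_2.$$
The character $\eta$ is unramified outside $2$, so it factors through $\Gal(\Q(\zeta_8)/\Q)$. It is therefore a character of $\Gamma$, determined by $\eta(\sigma)$ and $\eta(\gamma)$. This is the only global fact used in the next lemma.

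\begin{lema}\label{exchange}
Let $b$ be the label of $T_0/T_1$ and $a$ the label of $T_1/T_2$.
\begin{itemize}
\item[(i)] If $w\le10$ and $a>b$, there is a lattice $T_1'$ of index $2$ in $T_0$ such that the label of $T_0/T_1'$ is greater than $b$.
\item[(ii)] Suppose that $w\le7$, $a=b$, and $T_0/T_2$ is killed by $2$. Then $\eta(\gamma)=0$. If $\eta=0$, then for every lattice $T_1'$ strictly between $T_0$ and $T_2$, both $T_0/T_1'$ and $T_1'/T_2$ have label $a$.
\end{itemize}
\end{lema}

\begin{proof}
If $T_0/T_2$ is cyclic, multiplication by $2$ identifies $T_0/T_1$ with $T_1/T_2$ and maps $X^bA$ into $X^aA$. Then $a\le b$. So in both parts $T_0/T_2$ is killed by $2$.

Since $\eta$ is a character of $\Gamma$, we have $D(T_0/T_2)=Ee_1\oplus Ee_2$ with $\varphi(e_i)=e_i$. The module $M=N(T_0)/N(T_2)$ has a basis
$$n_1=X^ae_1,\qquad n_2=X^b(e_2+ze_1),\qquad z\in E.$$
We compute
$$\varphi(n_1)=X^an_1,\qquad\varphi(n_2)=X^bn_2+\beta n_1,\qquad\beta=X^{2b-a}(z^2+z).$$
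The first condition in (\ref{inherit}) gives $v(\beta)\ge0$ and $v(\beta)\ge a+b-w$. If $z$ has a pole of order $j\ge1$, then $v(\beta)=2b-a-2j$, and adding the two in the form $2v(\beta)\ge a+b-w$ gives
\begin{equation}\label{eleven}
w\ge3(a-b)+4j.
\end{equation}
Under the hypotheses of either part, $j\le1$. So $z=cX^{-1}+z_0$ with $c\in\F_2$ and $z_0\in A$. Replacing $e_2$ by $e_2+e_1$ if necessary, we assume that $z_0\in XA$.

For $g\in\Gamma$ put $y_g=g(z)-z+\eta(g)$. Then
$$g(n_2)=(g(X)/X)^b\,(n_2+X^{b-a}y_gn_1).$$
The other two conditions in (\ref{inherit}) give
$$v(y_\sigma)\ge a-b+1,\qquad v(y_\gamma)\ge a-b+2.$$
On the other hand, (\ref{action}) gives
$$y_\sigma\equiv\eta(\sigma)+c\pmod X,\qquad y_\gamma\equiv\eta(\gamma)+cX^2\pmod{X^3}.$$
As $a\ge b$, we deduce that $\eta(\sigma)=c$ and $\eta(\gamma)=0$.

In case (i) we deduce moreover that $c=0$. Then $\eta=0$, and the preimage $T_1'$ of $\F_2e_2$ is a lattice. The image of $M$ in $D(T_0/T_1')=Ee_1$ is spanned by $X^ae_1$ and $X^bz_0e_1$. So the label of $T_0/T_1'$ is $\min(a,b+v(z_0))>b$.

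In case (ii), if $\eta=0$ then $c=0$. Hence $M=X^aAe_1\oplus X^aAe_2$, which gives the last assertion.
\end{proof}

\begin{teo}\label{slope}
Let $V$ be an irreducible $\Q_2$-representation of $G_\Q$ with pro-$2$ image. Suppose that it is unramified outside $2$ and crystalline, with Hodge--Tate weights in an interval of length $w$. If $w\le10$, the mean of its Hodge--Tate weights is an integer. If $w\le7$, then $V$ is a power of $\chi$.
\end{teo}

\begin{proof}
We twist $V$ as above. Since the image is pro-$2$, every lattice has a sublattice of index $2$. Start with any lattice $T_0$. Given $T_i$, choose a sublattice $T_{i+1}$ of index $2$ for which the label of $T_i/T_{i+1}$ is as large as possible. By lemma \ref{exchange}(i), these labels are non-increasing. So they are eventually equal to an integer $\mu$.

Since $V$ is irreducible, it has finitely many lattices up to homothety. Hence, beyond the point where the labels become constant, the chain contains a lattice $T$ and also $2^kT$ for some $k\ge1$. The $kd$ labels between them add up to $kd\mu$.

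We use the following form of the Jordan--H\"older theorem. Any two composition series of a module of finite length are connected by moves that change one term at a time, and at each move the subquotient of length two involved is split. Such a move does not change the sum of the labels. Computing this sum with a refinement of $T\supset2T\supset\dots\supset2^kT$, and using (W2), we find
$$kd\mu=k(h_1+\dots+h_d).$$
This proves the first assertion.

Now let $w\le7$ and $l\ge1$. If $r$ is a multiple of $k$, then $2^{-r}T^{\oplus l}/2^rT^{\oplus l}$ has a composition series all of whose labels are $\mu$. By lemma \ref{exchange}(ii), the moves preserve this property. So every inclusion of index $2$ between lattices of $V^{\oplus l}$ has label $\mu$.

Let $\Lambda$ be the image of $\Z_2[G_\Q]$ in ${\rm End}(V)$. Under left multiplication it is a lattice in some $V^{\oplus l}$. It is a local ring with residue field $\F_2$, and its maximal ideal $J$ is spanned by $2$ and the elements $g-1$. Let $\ell$ be a non-zero linear form on $J/(J^2+2\Lambda)$. The lattices $\Lambda\supset J\supset\ker\ell$ give the character $\eta(g)=\ell(g-1)$, and $\eta$ determines $\ell$. By lemma \ref{exchange}(ii) we have $\eta(\gamma)=0$, which leaves only one possibility for $\ell$.

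Thus $J/(J^2+2\Lambda)$ has dimension at most $1$. So $\Lambda$ is generated by one element as a $\Z_2$-algebra, and it is commutative. The constituents of $V\otimes\bar\Q_2$ are then crystalline characters unramified outside $2$, that is, powers of $\chi$.
\end{proof}

This completes the proof of theorem \ref{main}. Combining theorems \ref{mod2}(i) and \ref{slope}, we also obtain the following case of the Fontaine--Mazur conjecture.

\begin{teo}\label{FM}
Let $V$ be a $2$-adic representation of $G_\Q$, of any dimension, unramified outside $2$ and crystalline with Hodge--Tate weights in $[0,5]$. Then $V$ is a successive extension of powers of the cyclotomic character.
\end{teo}

\section{Two Applications}

Let $\mathcal X$ be a smooth proper scheme over $\Z$. The representation $H^i(\mathcal X_{\bar\Q},\Q_2)$ is unramified outside $2$ and pure of weight $i$. By the crystalline comparison theorem, it is crystalline with weights in $[-i,0]$. Let $i\le5$. Theorem \ref{FM} shows that it is zero for odd $i$, and that its only constituent is $\chi^{-i/2}$ for even $i$. By the Hodge--Tate decomposition,
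$$H^b(\mathcal X_\Q,\Omega^a)=0\qquad\text{whenever }a\ne b\text{ and }a+b\le5.$$
This was proved for $a+b\le3$ in [Fo] and [Ab]. By Serre duality, if $\mathcal X_\Q$ has dimension at most $5$, then all its Hodge numbers off the diagonal vanish. In particular, no Calabi--Yau fourfold or fivefold over $\Q$ has a smooth proper model over $\Z$.

The second application is the analogue of the one given in [Di] for abelian surfaces of prime conductor. Let $p\ge17$, and let $\rho$ be a $p$-adic representation of $G_\Q$ that is crystalline at $p$ with distinct weights in $[0,5]$. Suppose that its conductor is a prime $q\ne p$. Then at most one irreducible constituent of its reduction is symplectic with multiplier $\chi^5$. Indeed, the product of the conductors of the constituents divides $q$. So if there were two such constituents, one would have level $1$, contrary to theorem \ref{main}.

\section{Final Comments}

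The bound $w\le10$ in theorem \ref{slope} is optimal. The $2$-adic representation attached to $\Delta$ is irreducible, has pro-$2$ image, and has weights $0$ and $11$. The number $11$ also appears in (\ref{eleven}): the first case not excluded in lemma \ref{exchange}(i) is $a-b=1$, $j=2$. Because of $\Delta$, theorem \ref{main} fails for $w=11$ and $n=2$.

For $w<11$ and $p>2w+3$, the cases left open are $w=7$ with $n=6,8$, and $w=9$ with $n=6,8,10$. Lemma \ref{switch} and theorem \ref{slope} cover all of them. So they would follow from theorem \ref{mod2}(i) with $[0,9]$ in place of $[0,5]$, which we have not proved. Already for $w=7$, proposition \ref{ram} only bounds the root discriminant by $2^{19/4}\approx26.9$. This exceeds the limit $22.38\ldots$ of the unconditional discriminant bounds.

\section{Bibliography}
\begingroup\small\parindent=0pt\parskip=3pt

[Ab] Abrashkin, V., {\it Modular representations of the Galois group of a local field, and a generalization of the Shafarevich conjecture}, Math. USSR-Izv. {\bf 35} (1990)

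[BLGGT] Barnet-Lamb, T., Gee, T., Geraghty, D., Taylor, R., {\it Potential automorphy and change of weight}, Ann. of Math. {\bf 179} (2014)

[B-G] Bellovin, R., Gee, T., {\it $G$-valued local deformation rings and global lifts}, Algebra Number Theory {\bf 13} (2019)

[Be] Berger, L., {\it Limites de repr\'esentations cristallines}, Compositio Math. {\bf 140} (2004)

[Bo] Booher, J., {\it Producing geometric deformations of orthogonal and symplectic Galois representations}, J. Number Theory {\bf 195} (2019)

[BCG] Boxer, G., Calegari, F., Gee, T., {\it Cuspidal cohomology classes for $\GL_n(\Z)$}, J. Amer. Math. Soc. {\bf 38} (2025)

[Ca1] Caraiani, A., {\it Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. {\bf 161} (2012)

[Ca2] Caraiani, A., {\it Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory {\bf 8} (2014)

[Ca-L] Caruso, X., Liu, T., {\it Some bounds for ramification of $p^n$-torsion semi-stable representations}, J. Algebra {\bf 325} (2011)

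[C-L] Chenevier, G., Lannes, J., {\it Automorphic forms and even unimodular lattices}, Springer (2019)

[Cou] \v{C}oupek, P., {\it Ramification bounds via Wach modules and $q$-crystalline cohomology}, preprint (2024)

[Di] Dieulefait, L., {\it The level $1$ weight $2$ case of Serre's conjecture}, arXiv:math/0412099

[D-P] Dieulefait, L., Pacetti, A., {\it Serre's conjectures for $\Q(\sqrt{13})$}, arXiv:2610.38884

[Fa] Fargues, L., {\it La filtration de Harder--Narasimhan des sch\'emas en groupes finis et plats}, J. Reine Angew. Math. {\bf 645} (2010)

[Fo] Fontaine, J.-M., {\it Sch\'emas propres et lisses sur $\Z$}, Proceedings of the Indo-French Conference on Geometry (Bombay, 1989), Hindustan Book Agency (1993)

[GHS] Gee, T., Herzig, F., Savitt, D., {\it General Serre weight conjectures}, J. Eur. Math. Soc. {\bf 20} (2018)

[Ha] Harbater, D., {\it Galois groups with prescribed ramification}, Contemp. Math. {\bf 174} (1994)

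[H-T] Herzig, F., Tilouine, J., {\it Conjecture de type de Serre et formes compagnons pour $\GSp_4$}, J. Reine Angew. Math. {\bf 676} (2013)

[Kh] Khare, C., {\it Serre's modularity conjecture: the level one case}, Duke Math. J. {\bf 134} (2006)

[K-W1] Khare, C., Wintenberger, J.-P., {\it On Serre's conjecture for $2$-dimensional mod $p$ representations of $\Gal(\bar\Q/\Q)$}, Ann. of Math. {\bf 169} (2009)

[K-W2] Khare, C., Wintenberger, J.-P., {\it Serre's modularity conjecture (I), (II)}, Invent. Math. {\bf 178} (2009)

[Ki] Kisin, M., {\it Modularity of $2$-adic Barsotti--Tate representations}, Invent. Math. {\bf 178} (2009)

[K-R] Kisin, M., Ren, W., {\it Galois representations and Lubin--Tate groups}, Doc. Math. {\bf 14} (2009)

[L-W] Levin, B., Wang-Erickson, C., {\it A Harder--Narasimhan theory for Kisin modules}, Algebr. Geom. {\bf 7} (2020)

[M-T] Moon, H., Taguchi, Y., {\it The non-existence of certain mod $2$ Galois representations of some small quadratic fields}, Proc. Japan Acad. Ser. A {\bf 84} (2008)

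[Po] Poitou, G., {\it Sur les petits discriminants}, S\'em. Delange--Pisot--Poitou {\bf 18} (1976/77), expos\'e 6

[Se] Serre, J.-P., {\it Local fields}, Springer (1979)

[Tat] Tate, J., {\it The non-existence of certain Galois extensions of $\Q$ unramified outside $2$}, Contemp. Math. {\bf 174} (1994)

[Wi] Wintenberger, J.-P., {\it Le corps des normes de certaines extensions infinies de corps locaux; applications}, Ann. Sci. \'Ecole Norm. Sup. {\bf 16} (1983)

\endgroup
\end{document}
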